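\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kh}{\mathfrak{h}}
\newcommand{\kc}{\mathfrak{c}}
\newcommand{\kz}{\mathfrak{z}}
\newcommand{\kj}{\mathfrak{j}}
\newcommand{\ku}{\mathfrak{u}}
\newcommand{\kD}{\mathfrak{D}}
\newcommand{\kR}{\mathfrak{R}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\ce}{\mathcal{E}}
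\newcommand{\cg}{\mathcal{G}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\crr}{\mathcal{R}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\xx}{\mathcal{X}}
\newcommand{\ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\varep}{\varepsilon}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Ab}{\mathrm{Ab}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\disc}{disc}

\title{\bf On the fundamental lemma for ramified endoscopic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a fundamental lemma for the Lie algebras of quasi-split groups over $\mathbb{F}_q(\!(\varep)\!)$, in large characteristic, without assuming that the group or its endoscopic group is unramified. The unit of the endoscopic Lie algebra is the transfer of the trace function of an explicit intersection complex, and the identity holds in each degree of the cohomology of the affine Springer fibers. More generally, every identity of endoscopic transfer between pure complexes holds degree by degree. This extends the geometric fundamental lemma of Kottwitz to arbitrary pure coefficients.
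\end{abstract}

\section{The main theorems}

Put $k=\mathbb{F}_q$, $F=k(\!(\varep)\!)$ and $\breve F=\bar k(\!(\varep)\!)$, and write $\co$, $\breve\co$ for the rings of integers. Let $\bG$ be a pinned split connected reductive group over $k$, with maximal torus $\bT$, center $\bZ$, root system $\Phi$ and Weyl group $W$. Let $\bt\subset\bg$ be the Lie algebras, and $\bc=\bt/W$. Let $\Theta$ be a finite group of pinned automorphisms of $\bG$. The characteristic $p$ of $k$ is assumed to be large with respect to the root datum and $\Theta$. Sheaves have coefficients in $\ql$, and \emph{pure} means pure of weight $0$.

Fix a character $\kappa:X_*(\bT)\to\ql^{\times}$. Let $\bH$ be the pinned split group with maximal torus $\bT$ whose positive coroots are the positive coroots of $\bG$ killed by $\kappa$. The stabilizer of $\kappa$ in $W\rtimes\Theta$ is $W_H\rtimes\Gamma$, where $\Gamma$ is the subgroup preserving $\Phi_H^+$. We assume that
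\begin{equation}\label{elliptic}
X_*(\bT)^{W_H\rtimes\Gamma}=0 .
\end{equation}
In particular $\kappa$ has finite order. The group $\Gamma$ acts by pinned automorphisms on $\bH$, and on $\bG$ through $\Theta$. A continuous homomorphism
$$
\rho:\mathrm{Gal}(F^{\rm sep}/F)\to\Gamma
$$
thus defines a quasi-split group $G$ over $F$ and an endoscopic group $H$ of $G$. \emph{We allow $\rho$ to be ramified.} Every elliptic endoscopic datum of a simply connected quasi-split group arises in this way. Condition \eqref{elliptic} also holds whenever $\kappa^2=1$ and $-1\in W\rtimes\Theta$.

Let $\co'$ be the normalization of $\co$ in the $\Gamma$-torsor given by $\rho$. The fiberwise identity component $\cg$ of $(\mathrm{Res}_{\co'/\co}\bG)^{\Gamma}$ is a special parahoric model of $G$, with Lie algebra $\kg(\co)=\bg(\co')^{\Gamma}$. We write $G_N$ and $\kg_N$ for their jets modulo $\varep^N$, $\bar G$ for the reductive quotient of the special fiber, $\bar\kg$ for its Lie algebra, and $\bar\kc=\bar\kg/\!/\bar G$. We put $\kc(\co)=\bc(\co')^{\Gamma}$. The same notation is used for $H$.

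Let $a_H\in\kc_H(\co)$ be \emph{$G$-regular}, which means that its image $a\in\kc(\co)$ is regular semisimple over $F$. The Kostant sections give elements $\gamma\in\kg(\co)$ and $\gamma_H\in\kh(\co)$, whose centralizers are canonically the same torus $T$. By \cite[\S7]{K1}, the group of components of $T(\breve F)$ is the group $X_*(T)_I$ of inertia coinvariants. Hence $\kappa$ defines a Frobenius invariant character of $T(\breve F)$. The affine Springer fiber
$$
\xx_\gamma=\{g\in G(\breve F)/\cg(\breve\co)\mid \Ad(g^{-1})\gamma\in\kg(\breve\co)\},
$$
with its reduced structure, has a $T(\breve F)$-invariant morphism $\ev:g\mapsto\Ad(g^{-1})\gamma$ to the stack $[\kg_N/G_N]$. Let $\Lambda\subset T(\breve F)$ be the group of the $\mu(\varep)^n$, $\mu\in X_*(T)^I$, for $n$ sufficiently divisible. The quotient $\Lambda\backslash\xx_\gamma$ is projective. This is \cite[\S3]{KL}, \cite[\S3.4]{N} for split groups, and the general case follows by taking fixed points under inertia. For a constructible complex $K$ on $[\kg_N/G_N]$, put
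$$
H^\bullet(\gamma,K)_\kappa=\text{the $\kappa$-eigenspace of $T(\breve F)$ in }H^\bullet\big((\Lambda\backslash\xx_\gamma)_{\bar k},\ev^*K\big).
$$
This does not depend on $n$. Let $f_K$ be the trace function of $K$, viewed as a function on $\kg(F)$ supported on $\kg(\co)$. As in \cite{GKM} and \cite[\S8.2]{N}, the Lefschetz formula gives
\begin{equation}\label{trace}
\sum_i(-1)^i\,\mathrm{Tr}\big(\mathrm{Fr},H^i(\gamma,K)_\kappa\big)=\mathrm{O}^\kappa_\gamma(f_K),
\end{equation}
where $\cg(\co)$ and the parahoric subgroup of $T(F)$ have volume $1$. As in \cite{N}, the transfer factor is normalized by the Kostant section; compare \cite{K2}.

Let $\kD_G=\prod_{\alpha\in\Phi}\alpha$ and $\kD_H$ be the discriminants, and let $r$ be the integer
$$
r=r(a_H)=\tfrac12\big(\val\,\kD_G(a)-\val\,\kD_H(a_H)-\rk\bar G+\rk\bar H\big).
$$
Given $K$ on $[\kg_N/G_N]$ and $K^H$ on $[\kh_N/H_N]$, we compare the graded Frobenius modules
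\begin{equation}\label{compare}
H^\bullet(\gamma,K)_\kappa\qquad\text{and}\qquad H^{\bullet-2r}(\gamma_H,K^H)_1(-r)
\end{equation}
for all finite extensions $k'/k$ and all $G$-regular $a_H\in\kc_H(\co\otimes k')$. We say that $K$ and $K^H$ \emph{match numerically} if the alternating traces of Frobenius are always equal. By \eqref{trace}, this says that $f_{K^H}$ is an endoscopic transfer of $f_K$ over every $k'$. We say that they \emph{match geometrically} if the two modules always have isomorphic semisimplifications in each degree.

The center $\bar Z$ of $\bar G$ lies in $T(\breve F)$ and acts trivially on $\xx_\gamma$. We will see that $\chi=\kappa|_{\bar Z}$ is independent of $a_H$. If $\chi\neq1$, then $H^\bullet(\gamma,\ql)_\kappa=0$, so the two unit elements cannot match. For unramified $G$ this happens exactly when $H$ is ramified. The constant sheaf has to be replaced by a complex with central character $\chi$, which we now define.

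Over a dense open subset $\bar\kc^{\,\circ}$ of the image of $\bar\kc_H\to\bar\kc$, the regular locus $\bar\kg^{\reg}\times_{\bar\kc}\bar\kc^{\,\circ}$ carries a unique $\bar G$-equivariant local system $\ce$ of rank one which is trivialized along the Kostant section and on which $\bar Z$ acts by $\chi$. Let $K_\chi$ be its intermediate extension to $\bar\kg$, shifted so that $\ce$ sits in degree $0$. We pull it back to $[\kg_1/G_1]$ and write $f_\chi$ for its trace function. When $\chi=1$, it is the constant sheaf.

\begin{thm}[Ramified fundamental lemma]\label{main}
The complex $K_\chi$ and the constant sheaf on $[\kh_1/H_1]$ match geometrically. In particular, for every $G$-regular $a_H\in\kc_H(\co)$,
$$
\mathrm{O}^\kappa_\gamma(f_\chi)=q^{\,r}\,\mathrm{SO}_{\gamma_H}\big(1_{\kh(\co)}\big).
$$
\end{thm}

\begin{example}\label{sp}
Let $G=\mathrm{Sp}_{2n}$ and $H=\mathrm{Sp}_{2n-2m}\times\mathrm{SO}_{2m}$, $1\le m\le n$, where the orthogonal factor is attached to a ramified quadratic extension. For $X\in\kg(\co)$, let $Q_X$ be the quadratic form $v\mapsto\langle \bar Xv,v\rangle$ on $k^{2n}$, and let $\disc Q_X$ be the determinant of its nondegenerate quotient. Let $\eta$ be the quadratic character of $k^\times$, and $x_-$ the nilpotent element of the Kostant section. Then
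$$
f_\chi(X)=\begin{cases} q^{\,j}\,\eta\big((-1)^j\disc Q_X/\disc Q_{x_-}\big)&\text{if }\dim\ker\bar X=2j+1,\\ 0&\text{if }\dim\ker\bar X\text{ is even.}\end{cases}
$$
This one function transfers to the unit element for all of these groups $H$.
\end{example}

We deduce Theorem \ref{main} from a general result on complexes of arbitrary level $N$. We abbreviate ``universally locally acyclic'' to ULA.

\begin{thm}\label{principle}
Let $B$ be a smooth geometrically connected variety over $k$. Let $K$ and $K^H$ be pure complexes on $B\times[\kg_N/G_N]$ and $B\times[\kh_N/H_N]$ which are ULA over $B$. Suppose that $K_b$ and $K^H_b$ match numerically for all closed points $b$ of a dense open subset of $B$. Then they match geometrically for all closed points $b$ of $B$.

In particular, two pure complexes which match numerically match geometrically.
\end{thm}

As an application, let $G=\mathrm{GL}_d$, let $\kappa$ have values in $\{\pm1\}$, and let $\rho$ be trivial. Then $H=\mathrm{GL}_{d'}\times\mathrm{GL}_{d''}$ is a Levi factor of a parabolic subgroup $P=HU$. Let $i:\mathfrak p_N\to\kg_N$ be the inclusion and $\pi:\mathfrak p_N\to\kh_N$ the projection. The constant term of $K$ is $K_P=\pi_!\,i^*K[2\dim\ku_N](\dim\ku_N)$.

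\begin{cor}\label{levi}
For every $N$ and every pure complex $K$ on $[\kg_N/G_N]$, the complexes $K$ and $K_P$ match geometrically.
\end{cor}

For $K=\ql$, the corollary is the geometric fundamental lemma conjectured by Kottwitz, up to semisimplification. Laumon \cite{La} proved that lemma assuming the purity of affine Springer fibers, and Chen \cite{C} removed the assumption. We do not use that purity either. For unramified $G$ and $H$, the fundamental lemma is due to Laumon and Ng\^o \cite{LN} for unitary groups and to Ng\^o \cite{N} in general; see also \cite{GWZ}, and Yun \cite{Y} for the parabolic Hitchin fibration. Ng\^o's theorem is an input to our proof.

Over $p$-adic fields, transfers to ramified endoscopic groups exist by \cite{W1} and \cite{N}, but this gives no formula for them. Kazhdan and Varshavsky \cite{KV} computed the transfer of the Deligne--Lusztig functions, and showed that it is zero when $H$ is ramified. Waldspurger \cite{W2,W3} studied the transfer of the functions attached to cuspidal character sheaves, allowing ramified endoscopic groups. The function $f_\chi$ is of that kind only in the extreme case where $H$ is a torus. These works concern orbital integrals and not the individual cohomology groups. Our results are limited to Lie algebras in equal characteristic, and we do not claim that the isomorphisms are canonical.

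The global part of the proof adapts the geometry of \cite{N} to equivariant Higgs bundles, which were used for ramified groups by Oblomkov and Yun \cite{OY}. Local acyclicity takes the place of the support theorem, in the spirit of Migliorini and Shende \cite{MS}. The complex $K_\chi$ belongs to Lusztig's generalized Springer theory \cite{Lu}, and Lemma \ref{alcove} is a twisted form of a result of Borel, Friedman and Morgan \cite{BFM}.

\section{Proof of the theorems}

We use the fundamental lemma in the following form.

\begin{thm}[Ng\^o {\cite[th\'eor\`eme 1.11.1]{N}}]\label{ngo}
If $\rho$ is unramified, the two constant sheaves match numerically.
\end{thm}

The plan is to write $K_\chi$ and $\ql$ as averages over two ULA families, whose generic members match by a direct computation. We then prove Theorem \ref{principle}, which gives the matching of all the members.

\paragraph{Local preliminaries.}
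Fix a generator of the tame inertia group. It gives compatible primitive roots of unity $\zeta_e\in\bar k$, for $e$ prime to $p$. Fix an isomorphism $\exp$ from $\mathbb Q/\mathbb Z$ to the roots of unity in $\ql$, and define $\iota:\bar k^\times\to\ql^\times$ by $\iota(\zeta_e)=\exp(1/e)$. Write $\kappa=\exp\langle\beta,\cdot\rangle$ with $\beta\in X^*(\bT)\otimes\mathbb Q$.

Let $\sigma=w\theta\in\Gamma$ be the image of the generator under $\rho$, with $w\in W$ and $\theta\in\Theta$. Over $\bar k$ we have $\bar G=(\bG^\theta)^0$, $\bar H=(\bH^\sigma)^0$ and $\bar Z=\bZ\cap\bar G$. The principal $\mathfrak{sl}_2$-triple of the pinning of $\bg$ is also principal in $\bar\kg$. Hence the Kostant slice of $\bar\kg$ is the $\theta$-fixed part of that of $\bg$, and $\bar\kc=\bc^\theta$. The same holds for $H$.

We have $\kD_G=\pm\kD_H\kR^2$, where $\kR$ is the product of the roots in $\Phi^+\setminus\Phi_H$. The polynomial $\kR$ is $W_H$-invariant, and $\sigma$ multiplies it by $\det w=(-1)^{\rk\bar G-\rk\bar H}$. This is why $r$ is an integer.

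\begin{lem}\label{constancy}
For given $a_H$ and $N$, there is an integer $n$ such that the modules \eqref{compare} are unchanged when $a_H$ is replaced, over any $k'$, by an element congruent to it modulo $\varep^n$.
\end{lem}

\begin{proof}
It suffices to treat $G$. Let $\kj_a=\Lie T(\breve F)\cap\kg(\breve\co)$. By the basic property of the regular centralizer \cite[\S2.1]{N}, we have $\Ad(g^{-1})\kj_a\subset\kg(\breve\co)$ for all $g\in\xx_\gamma$. The map $G\times\Lie T\to\kg$ is smooth at $(1,\gamma)$, so the Kostant representative of a nearby element is rationally conjugate to some $\gamma'\in\Lie T$ close to $\gamma$. The character $\kappa$ of $T(\breve F)$ is the same for $\gamma$ and $\gamma'$. So is $\kj_a$, because it is the inertia invariant part of the lattice spanned by the gradients of the basic invariant polynomials. If $\gamma'-\gamma\in\varep^N\kj_a$, it follows that $\xx_{\gamma'}=\xx_\gamma$, with the same morphism $\ev$.
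\end{proof}

\begin{lem}\label{central}
Let $T$ be a torus over $\breve F$ with cocharacter lattice $X_*(\bT)$, on which the generator of inertia acts by an element $s\in W\rtimes\Theta$ fixing $\kappa$. Put $\lambda_s=\beta-s\beta\in X^*(\bT)$. Then $\kappa=\iota\circ\lambda_s$ on $\bT(\bar k)^s\subset T(\breve F)$. Consequently:
\begin{enumerate}
\item[(a)] $\chi=\iota\circ\lambda_\sigma|_{\bar Z}$ for every $a_H$;
\item[(b)] if $s\in W$, then $\kappa$ is trivial on $\bZ(\bar k)$ if and only if $s\in W_H$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e$ be the order of $s$, and $E=\bar k(\!(\varpi)\!)$ with $\varpi^e=\varep$. The norm $\mathrm N:\bT(E)\to T(\breve F)$ is surjective, and the class of $\mathrm N(y)$ in $X_*(T)_I$ is that of $\val(y)$ \cite[\S7]{K1}. Write $z\in\bT(\bar k)^s$ as $\mathrm N(\mu(\varpi)y_0)$ with $y_0\in\bT(\co_E)$. Then $\sum_is^i\mu=0$, and reduction modulo $\varpi$ gives
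$$
z=m(\zeta_e)\,\mathrm N(\bar y_0),\qquad m=\sum_{i=0}^{e-1}i\,s^i\mu .
$$
The character $\lambda_s$ kills norms, and $(1-s^{-1})m=e\,s^{-1}\mu$. Therefore
$$
\iota(\lambda_s(z))=\exp\langle\beta,s^{-1}\mu\rangle=\kappa(\mu)=\kappa(z).
$$

For $u\in W_H$ we have $\lambda_{us}\equiv\lambda_s$ modulo $\mathbb Z\Phi_H$, since $s\beta$ is integral on the coroots of $\bH$. This gives (a) and the ``if'' part of (b). Conversely, let $s\in W$ with $\lambda_s\in\mathbb Z\Phi$. The transformation $x\mapsto sx+\lambda_s$ lies in $\mathbb Z\Phi\rtimes W$ and fixes $\beta$. It is then a product of affine reflections fixing $\beta$, whose linear parts lie in $W_H$.
\end{proof}

Let $\kz$ be the Cartan subalgebra of $\bar\kh$ given by the pinning. It is a $k$-form of $\bt^\sigma$, and has finite morphisms $\kz\to\bar\kc_H\to\bar\kc$.

\begin{lem}\label{alcove}
Over $\bar k$, there is a standard Levi subgroup $L$ of $\bar G$ with the following properties.
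\begin{enumerate}
\item[(a)] An element of $W$ carries $\kz$ onto the center of $\Lie L$.
\item[(b)] The simply connected cover of the derived group of $L$ is a product of groups $\mathrm{SL}_{n_i}$.
\item[(c)] $\chi$ extends to a character $\chi_L$ of $Z(L)$, trivial on $Z(L)^0$, whose pull-back to the center of each $\mathrm{SL}_{n_i}$ is faithful.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y$ be a generic $\sigma$-fixed vector of $X_*(\bT)\otimes\mathbb R$. No root of $\bH$ vanishes at $y$, because $\sigma$ preserves $\Phi_H^+$. Conjugate $y$, $\sigma$ and $\beta$ by an element of $W$ which makes $y$ dominant, and keep the same notation. This does not change $\theta$, nor the restriction of $\lambda=\lambda_\sigma$ to $\bZ$. As $\theta y$ is dominant and $W$-conjugate to $y$, we get $\theta y=y=wy$. So the centralizer $\bM$ of $y$ is a $\theta$-stable standard Levi subgroup, and $w\in W_M$. Since $y$ is generic, $\bt^\sigma$ is the $\theta$-fixed part of the center of $\Lie\bM$. Hence $L=(\bM^\theta)^0$ satisfies (a).

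Let $V$ be the dual of the real span of the coroots of $\bM$. The transformation $\omega:x\mapsto\sigma x+\lambda$ of $V$ preserves the arrangement of the hyperplanes $\langle x,\alpha^\vee\rangle\in\mathbb Z$, $\alpha\in\Phi_M$. It fixes the image of $\beta$. This point lies on none of the hyperplanes, since $\Phi_M\cap\Phi_H=\emptyset$. Thus $\omega$ stabilizes an alcove. Moreover it has only one fixed point, since $V^\sigma=0$.

Take a simple factor of $\bM$ whose $\theta$-orbit has length $d$. Then $\omega^d$ acts on the corresponding simplex with a single fixed point, so it permutes the vertices transitively. An affine Dynkin diagram with a transitive cyclic group of automorphisms is of type $\tilde A_{n-1}$, and the group is that of the rotations. Hence $\omega^d$ is a rotation of order $n$. Its linear part is then in the Weyl group, so $\theta^d$ acts trivially on the factor. The orbit therefore contributes one group $\mathrm{SL}_n$ to $L$, by the map $g\mapsto\prod_{i<d}\theta^i(g)$. This proves (b).

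The character $\lambda$ has finite order on $\bT^\sigma$, which contains $Z(L)$. Put $\chi_L=\iota\circ\lambda|_{Z(L)}$. The pull-back of $\lambda$ to the center of $\mathrm{SL}_n$ is the class of the translation part $\sum_{i<d}\sigma^i\lambda$ of $\omega^d$ in the quotient $\mathbb Z/n$ of the weight lattice of the factor by its root lattice. This class is a generator, because the rotation has order $n$.
\end{proof}

\paragraph{Two families of complexes.}
Let $\kz^\circ\subset\kz$ be the complement of the kernels of those roots of $\bG$ which are not identically zero on $\kz$. Its points are regular for $\bH$. Under the identification of Lemma \ref{alcove}(a), their centralizer in $\bar G$ is $L$. The group $W_\chi=N_{\bar G}(L)/L$ acts on $\kz_{\bar k}$ over $\bar\kc$, and $\kz^\circ$ is a $W_\chi$-torsor over its image $\bar\kc^{\,\circ}$, which is open in the image of $\bar\kc_H$.

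We work over $\bar k$ for a moment. Let $\cn_L$ be the nilpotent cone of $L$, and $j$ the inclusion of its regular orbit. Let $\ce_L$ be the equivariant local system of rank one on that orbit with central character $\chi_L$. At a non-regular point of $\cn_L$, a non-trivial central element of some $\mathrm{SL}_{n_i}$ maps into the identity component of the stabilizer. It acts on the stalk of $j_*\ce_L$ both trivially and by $\chi_L$, so this stalk is zero. Thus $j_!\ce_L=j_*\ce_L$ is a shifted simple perverse sheaf.

Let $P=LU$ be the parabolic subgroup of $\bar G$ whose Lie algebra contains the nilpotent element $x_-$ of the Kostant section. Consider the proper morphism
\begin{equation}\label{induction}
\bar G\times^P(\kz+\cn_L+\ku)\longrightarrow\kz\times\bar\kg,\qquad (g,z+x+x')\mapsto\big(z,\Ad(g)(z+x+x')\big).
\end{equation}
Let $\mathcal I$ be the direct image of the sheaf defined by $j_!\ce_L$ on the source. Over $\kz^\circ$, the morphism is an isomorphism onto $\kz^\circ\times_{\bar\kc}\bar\kg$. There $\mathcal I$ is the extension by zero of a local system of rank one on $\kz^\circ\times_{\bar\kc}\bar\kg^{\reg}$, with central character $\chi$. It is trivial along the section $z\mapsto z+x_-$. By Kostant's theorem, this section is conjugate to the Kostant section by a morphism $\kz\to\bar G$.

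The group $\bar Z$ meets every component of the centralizer of a regular element. So an equivariant local system of rank one on the regular locus, trivialized along the Kostant section, is determined by its central character up to unique isomorphism. The local system above therefore descends to $\bar\kg^{\reg}\times_{\bar\kc}\bar\kc^{\,\circ}$, and then to $k$. This constructs $\ce$. It has finite order, so $K_\chi$ is pure.

Let $\ck$ be the intermediate extension to $\kz\times\bar\kg$ of the pull-back of $\ce$ to $\kz^\circ\times_{\bar\kc}\bar\kg^{\reg}$. Let $\ck^H$ be the intermediate extension to $\kz\times\bar\kh$ of the constant sheaf on $\kz^\circ\times_{\bar\kc}\bar\kh$. Both are shifted like $K_\chi$, so they are pure, and both are $W_\chi$-equivariant. The projections to $\bar\kg$ and $\bar\kh$ are finite on their supports, so they commute with intermediate extension. Moreover $\kz^\circ\times_{\bar\kc}\bar\kh$ is a $W_\chi$-torsor over a dense open subset of $\bar\kh$. Hence
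\begin{equation}\label{average}
(\mathrm{pr}_*\ck)^{W_\chi}=K_\chi,\qquad(\mathrm{pr}_*\ck^H)^{W_\chi}=\ql .
\end{equation}
For $u\in W_\chi$, composing the Frobenius of $\kz$ with $u$ defines a $k$-form $\kz_u$, on which $\ck$ and $\ck^H$ are defined in the same way.

We will use the following consequence of the definition of local acyclicity:
\begin{itemize}
\item[$(*)$] A direct summand of a complex which is ULA over an irreducible base is again ULA. If its generic fiber is zero, then it is zero.
\end{itemize}

\begin{lem}\label{ula}
The complexes $\ck$ and $\ck^H$ are ULA over $\kz$. For $z\in\kz^\circ$, the stalks of $\ck_z$ vanish outside $\bar\kg^{\reg}$.
\end{lem}

\begin{proof}
We may work over $\bar k$. The source of \eqref{induction}, with its sheaf, is locally a product with $\kz$. So $\mathcal I$ is ULA over $\kz$. It is semisimple by the decomposition theorem \cite{BBDG}. By $(*)$, it is the intermediate extension of its restriction to $\kz^\circ\times\bar\kg$. Hence $\mathcal I=\ck$, which gives both assertions on $\ck$.

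The space $\kz^\circ\times_{\bar\kc}\bar\kh$ is a disjoint union of $W_\chi$-translates of $\kz^\circ\times_{\bar\kc_H}\bar\kh$. The same argument, for $\bar H$ and its maximal torus, shows that $\ck^H$ is a direct sum of translates of the Grothendieck--Springer complex on $\kz\times\bar\kh$, which is ULA.
\end{proof}

\begin{prop}\label{generic}
Let $z\in\kz_u^\circ(k')$. For the pair $(\ck_z,\ck^H_z)$, both modules \eqref{compare} are $\ql[-2r](-r)$ if the reduction $\bar a\in\bar\kc$ of $a$ is the image of $z$. Otherwise both are zero.
\end{prop}

\begin{proof}
The second assertion is clear. Suppose that $\bar a$ is the image of $z$. The reduction of $a_H$ then lifts to $\kz^\circ$, so $\val\,\kD_H(a_H)=0$. By Hensel's lemma, inertia acts on $X_*(T)$ through $\sigma$. Let $E/\breve F$ be the splitting field of $T$, and $T^0$ the parahoric subgroup of $T(\breve F)$. Its toric rank is $\dim\kz=\rk\bar H$.

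By Lemma \ref{ula}, $\ev^*\ck_z$ is the extension by zero of a local system on the locus $\xx_\gamma^{\reg}$ where the reduction of $\Ad(g^{-1})\gamma$ is regular. Such a reduction is $\bar G$-conjugate to $\bar\gamma$. The conjugating element lifts to $\cg(\breve\co)$, because the transporter is smooth over $\co_E$ and $\sigma$ has order prime to $p$. Thus
$$
\xx_\gamma^{\reg}=T(\breve F)/J,\qquad J=T(\breve F)\cap\cg(\breve\co).
$$
The group $J$ is an extension of the centralizer of $\bar\gamma$ in $\bar G$ by a connected pro-unipotent group. Hence $\bar Z$ surjects onto $\pi_0(J)$, and our local system is the equivariant one attached to $\kappa|_J$, trivialized at the base point. It follows that
$$
H^\bullet(\gamma,\ck_z)_\kappa=H^\bullet_c\big(\Lambda\backslash T(\breve F)/J^0,\ql\big)_\kappa=H_c^\bullet(T^0/J^0,\ql).
$$
The toric rank of $J^0$ is $\dim Z(L)=\dim\kz$, so $T^0/J^0$ is a connected unipotent group.

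It remains to show that its dimension, which is the length of $\Lie T^0/\kj_a$, equals $r$. We measure colengths of $\co_E$-lattices by the valuation of $F$. Suppose that a lattice has a semilinear action of $\sigma$, whose eigenvalues on the special fiber are stable under inversion. Then the sublattice generated by the invariants has colength half the number of eigenvalues different from $1$.

We apply this to two lattices. The first is $\bt\otimes\co_E$, with invariants $\Lie T^0$. It gives the colength $\frac12(\dim\bt-\rk\bar H)$. The second is the centralizer $\mathbf j$ of $\gamma$ in $\bg(\co_E)$, with invariants $\kj_a$. An invariant form identifies $\mathbf j$ with $a^*T^*\bc$. The eigenvalues of $\theta$ on its special fiber are those on $\bt$, since $\bc^\theta$ is connected and $\bt\to\bc$ is \'etale at the regular points of $\bt^\theta$. This gives the colength $\frac12(\dim\bt-\rk\bar G)$. Finally, the Jacobian of $\bt\to\bc$ is the product of the positive roots, so $\mathbf j$ has colength $\frac12\val\,\kD_G(a)$ in $\bt\otimes\co_E$. Altogether,
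$$
\dim T^0/J^0=\tfrac12\big(\val\,\kD_G(a)-\rk\bar G+\rk\bar H\big)=r.
$$
For $H$, every point of $\xx_{\gamma_H}$ is regular, the coefficients are constant, and the same computation gives dimension $0$.
\end{proof}

\paragraph{The Hitchin fibration.}
Embed $\Gamma$ in a symmetric group $\mathfrak S$. By weak approximation and Krasner's lemma, there is an $\mathfrak S$-torsor over $k(\varep)$ which is induced from $\rho$ at $\varep=0$, is trivial at infinity, and has Frobenius elements in every conjugacy class. It is connected, since no proper subgroup of a finite group meets all the classes. It is therefore the function field of a smooth projective curve $C'$. This curve has a rational point $\infty'$ over infinity, so it is geometrically connected.

Put $C=C'/\Gamma$, and let $\infty\in C$ be the image of $\infty'$. By construction, $C$ has a place $v_0$ with completion $F$ at which the covering $C'\to C$ gives $\rho$. Let $S$ consist of $v_0$ and the branch points of this covering. Everything above applies at each place $v$ of $C$.

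Let $\cg$ now be the fiberwise identity component of $(\mathrm{Res}_{C'/C}\bG)^\Gamma$. Let $D$ be twice a divisor of large degree on $C$, disjoint from $S\cup\{\infty\}$. Let $\cm$ be the algebraic stack of pairs $(E,\phi)$, where $E$ is a $\cg$-torsor and $\phi\in H^0(C,\ad(E)(D))$. Such a pair defines a $\Gamma$-equivariant Higgs bundle $(E',\phi)$ for $\bG$ on $C'$. Its characteristic lies in the vector space $\ca$ of $\Gamma$-invariant sections over $C'$ of the twist of $\bc$ by $\co(D)$. The resulting morphism $\cm\to\ca$ has a Kostant section.

A generically regular semisimple $a\in\ca(\bar k)$ defines a torus $T$ over $\bar k(C)$. We call $a$ \emph{anisotropic} if $T$ is. By \eqref{elliptic}, this fails exactly when $a$ comes from a proper $\Gamma$-stable standard Levi subgroup. The bases of these subgroups are finite over $\ca$, so the anisotropic locus is open.

\begin{prop}\label{proper}
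Over the anisotropic locus, $\cm$ is a Deligne--Mumford stack, proper over the base, and the evaluation morphism $\cm\to\prod_{v\in S}[\kg_{v,N}/G_{v,N}]$ is smooth if $\deg D$ is large.
\end{prop}

\begin{proof}
Let $S'$ and $D'$ be the pull-backs of $S$ and $D$ to $C'$. The obstructions to smoothness lie in the $\Gamma$-invariants of
$$
\mathbb H^2\big(C',\ \ad(E')(-NS')\xrightarrow{\ [\phi,\cdot]\ }\ad(E')(D'-NS')\big).
$$
By Serre duality, this group is dual to the space of sections of $\ad(E')\otimes\omega_{C'}(NS'-D')$ which commute with $\phi$. The line bundle has negative degree, so such a section is nilpotent. Generically it lies in a Cartan subalgebra, so it is zero.

The canonical parabolic reduction of $E'$ is $\Gamma$-invariant, and the central part of its slope vanishes by \eqref{elliptic}. Suppose that its slope along a simple root exceeds a suitable constant depending on $D$. Then $\phi$ preserves the coarser reduction defined by the $\Gamma$-orbit of that root, and $T$ lies in a proper parabolic subgroup. So only finitely many Harder--Narasimhan types occur over the anisotropic locus, and $\cm$ is of finite type there. An automorphism of $(E,\phi)$ is a section of $T$ which is bounded at every place. The automorphisms thus form a subgroup of the monodromy invariants in $\bT$, which is finite and \'etale.

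We check the valuative criterion. Let $R$ be a complete discrete valuation ring with algebraically closed residue field, and $a$ an $R$-point of the anisotropic locus. A pair $(E,\phi)$ defined outside finitely many closed points of $C_R$ extends uniquely. Indeed, $E'$ extends to the regular surface $C'_R$ by \cite[th\'eor\`eme 6.13]{CS}, and then so do $\phi$ and the action of $\Gamma$. Along $S_R$, the local type of the tame action is constant, and the reduction to the connected group scheme $\cg$ is a section of a finite \'etale scheme, which extends. It therefore suffices to extend objects and isomorphisms across the generic point $\mathfrak p$ of the special fiber. Near $\mathfrak p$, the pairs with characteristic $a$ are the torsors under a torus $T$.

After a finite extension of $R$, the $T$-torsor attached to a pair on the generic fiber is generically trivial, because $H^1$ of a torus vanishes over the function field of a curve over an algebraically closed field. So it extends across $\mathfrak p$. An isomorphism between the generic fibers of two extensions has a valuation at $\mathfrak p$, which is a Galois invariant cocharacter of $T_{\mathfrak p}$. This is zero by anisotropy, so the isomorphism extends.
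\end{proof}

Let $\tilde\ca$ be the space of pairs $(a,\tau)$, with $a$ anisotropic and $\tau$ a regular element of $\bt$ over $a(\infty')$. It is \'etale over $\ca$. Let $f:\tilde\cm\to\tilde\ca$ be the base change of $\cm$. The element $\tau$ identifies $T$ with $\bT$ on the formal disc at $\infty$. The geometric monodromy of $T$ thus becomes a subgroup $W_a\subset W\rtimes\Theta$. Moreover $X_*(\bT)$ acts on $\tilde\cm$ by modifications at $\infty$. This action is defined over $k$, and commutes with $f$ and with the evaluations at $S$.

Suppose given a complex $K_v$ on $[\kg_{v,N}/G_{v,N}]$ for each $v\in S$, and put $K_v=\ql$ at the other places. Let $K_S$ be the pull-back to $\tilde\cm$ of the exterior product of the $K_v$ over the geometric points of $S$. Let $\gamma_v$ be the Kostant representative of $a$ at $v$. The next statement is a cohomological form of the product formula of \cite[\S4.15]{N}.

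\begin{prop}\label{product}
Let $(a,\tau)\in\tilde\ca(\bar k)$. Let $\Sigma\subset C(\bar k)$ be a finite set containing $S$, $\infty$ and the zeros of $\kD_G(a)$. The generalized $\kappa$-eigenspace of $X_*(\bT)$ in $H^\bullet(\cm_a,K_S)$ is zero unless $W_a$ fixes $\kappa$. In that case it is
$$
H^\bullet(\Ab,\ql)\otimes\bigotimes_{v\in\Sigma}H^\bullet(\gamma_v,K_v)_\kappa ,
$$
where $\Ab$ is an abelian variety whose isogeny class depends only on $T$. If $(a,\tau)$ and $\Sigma$ are defined over $k'$, this is compatible with Frobenius.
\end{prop}

\begin{proof}
Let $\ct$ be a smooth model of $T$ on $C$ which is a torus outside $\Sigma$, and such that $\ct(\breve\co_v)$ is a deep congruence subgroup for $v\in\Sigma$. We may assume that this subgroup acts trivially on $\xx_{\gamma_v}$ and on its $G_{v,N}$-torsor, and that $\ct$ has no non-trivial global section. The $\ct$-torsors then form a smooth commutative group $\cp$. Gluing defines a homomorphism
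$$
Q=\prod_{v\in\Sigma}T(\breve F_v)/\ct(\breve\co_v)\longrightarrow\cp .
$$
We recall two facts about tori; see \cite[\S\S4.8, 4.10]{N} and \cite{H}. First, $\pi_0(\cp)=X_*(\bT)_{W_a}$, compatibly with $\pi_0(Q)=\prod_vX_*(T)_{I_v}$. Second, the cokernel of $Q^0\to\cp^0$ is an abelian variety. It is the identity component of the moduli space of torsors under the connected N\'eron model of $T$. Since $T$ is anisotropic, $\pi_0(\cp)$ and the kernel of $Q^0\to\cp^0$ are finite.

Over $C\setminus\Sigma$, a point of $\cm_a$ differs from the Kostant point by a $T$-torsor, and $T$-torsors over $\breve F_v$ are trivial. So the gluing morphism $\prod_v\xx_{\gamma_v}\times\cp\to\cm_a$ is a $Q$-torsor on the groupoids of $\bar k$-points. As $\cp(\bar k)$ is a torsion group, we can choose the lattices so that $\Lambda=\prod_v\Lambda_v$ maps to zero in $\cp$. Put $Z=\prod_v\Lambda_v\backslash\xx_{\gamma_v}$.

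Over a finite field, an extension of an abelian variety by a connected commutative affine group splits up to isogeny \cite[\S7.5]{N}. Choose an abelian subvariety $\Ab\subset\cp^0$, defined over $k'$, such that $\Ab\times Q^0\to\cp^0$ is an isogeny. Let $\cp_1=\Ab\cdot\cp(k'')$, where the finite field $k''$ is so large that $\cp_1$ meets every component of $\cp$. The inverse image $\Delta$ of $\cp_1$ in $(Q/\Lambda)(\bar k)$ is finite and surjects onto $\pi_0(Q/\Lambda)$. The morphism
$$
[(Z\times\cp_1)/\Delta]\longrightarrow\cm_a
$$
is proper and is an equivalence on $\bar k$-points. Hence
$$
H^\bullet(\cm_a,K_S)=\big(H^\bullet(Z,\boxtimes_v\ev^*K_v)\otimes H^\bullet(\Ab,\ql)\otimes\ql[\pi_0(\cp_1)]\big)^\Delta .
$$

Decompose the last factor into characters. The group $\Delta\cap Q^0$ acts trivially on the first two factors. So only the characters $\kappa'$ which factor through $\pi_0(\cp)$ contribute, and the contribution of $\kappa'$ is $H^\bullet(\Ab,\ql)\otimes\bigotimes_vH^\bullet(\gamma_v,K_v)_{\kappa'}$. On this summand $X_*(\bT)$ acts through the factor at $\infty$, hence by $\kappa'$. All the choices are stable under Frobenius.
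\end{proof}

Both propositions apply to $H$ and the trivial character. Let $\tilde\ca_H$ be the space of pairs $(a_H,\tau)$, with $a_H$ anisotropic and $\tau$ a $\bG$-regular element of $\bt$ over $a_H(\infty')$. The morphism $\ca_H\to\ca$ is graded, and the inverse image of $0$ is $\{0\}$, so it is finite. Hence $\nu:\tilde\ca_H\to\tilde\ca$ is finite. It is also injective on geometric points, because $\bc_H\to\bc$ is \'etale over $a(\infty')$ and $C'$ is connected.

\begin{proof}[Proof of Theorem \ref{principle}]
At $v_0$ we take the given complexes $K$ and $K^H$, with their parameter $b\in B$. At each other $v\in S$, we choose a rational point $z_v$ of the local space $\kz^\circ$, which exists as $p$ is large, and we take $\ck_{z_v}$ and $\ck^H_{z_v}$. These are pure, being fibers of pure ULA complexes.

By Proposition \ref{proper} and Deligne's theorem, $f_*K_S$ is a pure complex on $B\times\tilde\ca$, ULA over $B$. It decomposes into generalized eigen-summands under $X_*(\bT)$. Let $\crr_\kappa$ be the summand for $\kappa$.

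\smallskip
\emph{Step 1: the support of $\crr_\kappa$.} Suppose that the stalk of $\crr_\kappa$ at $(b,a,\tau)$ is non-zero. By Proposition \ref{product}, $W_a\subset W_H\rtimes\Gamma$. The monodromy of $T$ therefore gives a homomorphism $\xi$ from the Galois group of $\bar k(C)$ to $\Gamma$. At a place $v\notin S$, the center $\bZ$ acts trivially on $\xx_{\gamma_v}$ and on the coefficients, and the local factor is non-zero. By Lemma \ref{central}(b), $\xi$ is unramified at $v$.

Since $|\Gamma|$ is prime to $p$, there are only finitely many such $\xi$. Each defines a form $H_\xi$ of $\bH$. The points $(a,\tau)$ which give $\xi$ form the image of $\tilde\ca_{H_\xi}$. Indeed, the reduction of the monodromy lifts $a$ to a rational section of the twist of $\bc_H$, and this section is regular because $\bc_H\to\bc$ is finite. These images are closed and pairwise disjoint, and $\nu(\tilde\ca_H)$ is one of them. So the restriction $\crr$ of $\crr_\kappa$ to $B\times\nu(\tilde\ca_H)$, extended by zero, is a direct summand of $\crr_\kappa$. In particular it is pure and ULA over $B$.

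\smallskip
\emph{Step 2: comparison with $H$.} The integer
$$
r_D=\sum_{v\in C(\bar k)}r_v(a_H)=\tfrac12\Big(|\Phi\setminus\Phi_H|\deg D-\sum_{v\in S(\bar k)}(\rk\bar G_v-\rk\bar H_v)\Big)
$$
does not depend on $a_H$. Put
$$
\crr'=\nu_*(f_{H,*}K^H_S)_1[-2r_D](-r_D).
$$
This is also pure and ULA over $B$. Let $B^\circ$ be the open subset in the hypothesis. We compute the traces of Frobenius on $\crr$ and $\crr'$, at a point of $B^\circ\times\tilde\ca$ over a finite field, by Proposition \ref{product}. The abelian factors agree. The local factors agree at $v_0$ by hypothesis, at the other places of $S$ by Proposition \ref{generic}, and outside $S$ by Theorem \ref{ngo}. By the Chebotarev theorem, $\crr$ and $\crr'$ have the same class in the Grothendieck group of $B^\circ\times\tilde\ca$. Their perverse cohomology sheaves in degree $i$ have weight $i$. So ${}^p\mathcal H^i(\crr)$ and ${}^p\mathcal H^i(\crr')$ have the same simple constituents over $B^\circ$, with multiplicities.

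Over $\bar k$, a pure complex is the direct sum of its shifted simple constituents \cite[5.3.8, 5.4.5]{BBDG}. By $(*)$, no constituent of $\crr$ or $\crr'$ is supported over $B\setminus B^\circ$. The constituents therefore agree on all of $B\times\tilde\ca$. Since the perverse and Jordan--H\"older filtrations split over $\bar k$, it follows that the stalks of $\crr$ and $\crr'$ at every point over a finite field have isomorphic semisimplifications in each degree.

\smallskip
\emph{Step 3: return to the local fibers.} Let $b\in B$ be a closed point, and let $a_H^0$ be a $G$-regular local element at $v_0$. After extending $k$, we may assume that both are defined over $k$. Fix a regular $\tau\in\bt(k)$. Consider the $a_H\in\ca_H$ which approximate $a_H^0$ as in Lemma \ref{constancy}, reduce to the image of $z_v$ at the other places $v\in S$, and take the image of $\tau$ as value at $\infty'$. For $\deg D$ large, they form a non-empty affine subspace, whose codimension is independent of $D$.

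A generic point of this subspace is anisotropic. Indeed, by Riemann--Roch, the images of the bases of the proper Levi subgroups of $H$ have codimension tending to infinity with $\deg D$. A generic point also satisfies
$$
\val_v\,\kD_H(a_H)+\val_v\,\kR(a_H)\le1\qquad\text{for all }v\notin S.
$$
Indeed, the subspace surjects onto the $1$-jets at each $v\notin S\cup\{\infty\}$, and the bad jets have codimension at least $2$, because the divisor $\kD_H\kR=0$ of $\bc_H$ is reduced. These two conditions are thus satisfied by some $k'$-point $a_H$, for every $k'/k$ of sufficiently large degree.

For such a point, the modules \eqref{compare} at any place $v\ne v_0$ are lines in degree $2r_v$, with the same Frobenius eigenvalue. For $v\in S$ this is Proposition \ref{generic}. For $v\notin S$ we are in the simple cases of \cite[\S8.3]{N}. The fiber for $H$ is discrete and homogeneous under $T(\breve F_v)$. So is the fiber for $G$ if $\kR$ is a unit at $v$. Otherwise the fiber for $G$ is a union of infinite chains of projective lines. The lattice $X_*(\bT)$ permutes the lines simply transitively, and a coroot $\alpha^\vee$ with $\kappa(\alpha^\vee)\neq1$ shifts each chain by one step. The $\kappa$-parts of $H^0$ and $H^1$ then vanish, and that of $H^2$ is a line. In each case Theorem \ref{ngo} gives the non-vanishing and the eigenvalue.

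We apply Step 2 at $(b,a,\tau)$ and cancel these lines in Proposition \ref{product}. We find that
$$
H^\bullet(\Ab,\ql)\otimes H^\bullet(\gamma,K_b)_\kappa\qquad\text{and}\qquad H^\bullet(\Ab,\ql)\otimes H^{\bullet-2r}(\gamma_H,K_b^H)_1(-r)
$$
have the same trace of the Frobenius of $k'$ in each degree, where $\gamma$ and $\gamma_H$ are attached to $a_H^0$. As $H^0(\Ab,\ql)=\ql$, induction on the degree removes the first factor. So, in each degree, all sufficiently large powers of the Frobenius of $k$ have the same trace on the two modules \eqref{compare}. This determines the eigenvalues with their multiplicities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u\in W_\chi$. By Lemma \ref{ula} and Proposition \ref{generic}, Theorem \ref{principle} applies to $\ck$ and $\ck^H$ over $B=\kz_u$. So $\ck_z$ and $\ck^H_z$ match for every $z\in\kz_u(k)$. Taking traces in \eqref{average}, we obtain
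$$
f_\chi=\frac1{|W_\chi|}\sum_{u\in W_\chi}\ \sum_{z\in\kz_u(k)}f_{\ck_z},\qquad
1_{\kh(\co)}=\frac1{|W_\chi|}\sum_{u\in W_\chi}\ \sum_{z\in\kz_u(k)}f_{\ck^H_z}.
$$
This gives the identity of orbital integrals. The same argument works over every finite extension of $k$, so $K_\chi$ and $\ql$ match numerically. They are pure, and Theorem \ref{principle} with $B$ a point shows that they match geometrically.
\end{proof}

\begin{proof}[Proof of Corollary \ref{levi}]
Take for $\Theta$ the group generated by the pinned opposition involution, so that \eqref{elliptic} holds. Up to shift and twist, $K_P$ is the hyperbolic localization of $K$ for a cocharacter defining $P$. Hyperbolic localization of $\mathbb G_m$-equivariant complexes preserves purity \cite{Br}, so $K_P$ is pure. Its trace function is $X\mapsto\int_{\ku(\co)}f_K(X+Y)\,dY$. Harish-Chandra's descent formula reads
$$
\mathrm O_\gamma(f_K)=|\kD_G(a)/\kD_H(a_H)|^{-1/2}\,\mathrm O_{\gamma_H}(f_{K_P}).
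$$
Stable conjugacy is the same as conjugacy in these groups. So $K$ and $K_P$ match numerically, and Theorem \ref{principle} applies.
\end{proof}

It remains to justify the formula of Example \ref{sp}. There $\chi(-1)=-1$, and the image of $\bar\kc_H$ is the hyperplane $\det=0$ of $\bar\kc$. The minimal nilpotent orbit of $\bar\kg$ is $(\mathbb A^{2n}\setminus\{0\})/\{\pm1\}$. The extension by zero of its sign local system is a shifted simple perverse sheaf, hence so is its Fourier transform. The trace function of the latter is proportional to
$$
\sum_{v\in k^{2n}}\big(\psi(Q_X(v))-\psi(c\,Q_X(v))\big),
$$
where $\psi$ is a non-trivial additive character and $c\in k^\times$ is not a square. The sum is zero if $Q_X$ has even rank. If $Q_X$ has corank $2j+1$, it is $2q^{2j+1}g^{2n-2j-1}\eta(\disc Q_X)$, where $g$ is the Gauss sum, $g^2=\eta(-1)q$.

On the locus of corank one, the Fourier transform is therefore geometrically a local system of order two, and its central character is $\chi$. This locus contains the Kostant section over the hyperplane. That section is an affine space, so the local system is geometrically constant along it. Hence the Fourier transform is $K_\chi$ up to a shift and a constant twist, and the normalization $f_\chi(x_-)=1$ gives the formula.

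\end{document}
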